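\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cV{{\mathcal V}}
\newcommand\cX{{\mathcal X}}
\newcommand\ep{\varepsilon}
\newcommand\dbar{\overline\partial}
\newcommand\ddc{\sqrt{-1}\,\partial\overline\partial}
\newcommand\reg{{\rm reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
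\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{On the uniqueness of singular cscK metrics\\ and of cscK degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Calabi's program \cite{Ca} looks for a canonical metric in a given K\"ahler class, the first candidates being the K\"ahler metrics of constant scalar curvature (cscK). The word canonical is justified by a uniqueness theorem: on a compact manifold, two cohomologous cscK metrics differ by an automorphism. After the K\"ahler-Einstein case \cite{BM} and many partial results, this was proved by Berman-Berndtsson \cite{BB}. Chen-P\u aun-Zeng \cite{CPZ} gave another proof, by deforming the metrics into twisted cscK metrics.

The program cannot stay within smooth manifolds. A semistable manifold is only expected to \emph{degenerate} to a cscK space, which is in general singular, and singular spaces also appear at the boundary of moduli spaces. There are then two uniqueness questions: is the metric on the limit unique, and is the limit itself unique? For Fano varieties both have positive answers, but the proofs rely on the Ding functional or on the minimal model program, and these tools are not available for a general polarization.

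\medskip
\noindent In this article we answer both questions for all polarized varieties with Kawamata log terminal (klt) singularities. Let $X$ be a projective klt variety of dimension $n$ and let $L$ be an ample line bundle. We embed $X$ in $\bP^N$ by a multiple of $L$, and we denote by $h$ the induced Fubini-Study metric on $L$ and by $\omega$ its curvature. A smooth metric on $K_X$ defines a volume form $\mu$ of finite mass on $X_\reg$, whose Ricci form will be denoted by $\theta$. The K-energy is the functional
\[
\cK(\varphi)=\int_X\log\frac{\omega_\varphi^n}{\mu}\,\omega_\varphi^n+J_{-\theta}(\varphi),\qquad \omega_\varphi=\omega+\ddc\varphi,
\]
on the space $\cE^1$ of potentials of finite energy (see Section \ref{sect2} for the notation). By a \emph{cscK metric} on $(X,L)$ we mean a current $\omega_\varphi$ such that $\varphi$ minimizes $\cK$. If $X$ is smooth this is the usual notion \cite{BB}, \cite{BDL}, \cite{CC2}, and if $L=-K_X$ it is the notion of singular K\"ahler-Einstein metric \cite{BBEGZ}. The first question is settled as follows.

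\begin{thm}\label{thm1}
Let $(X,L)$ be a polarized klt variety.
\begin{enumerate}
\item[{\rm(1)}] If $\omega_\varphi$ is a cscK metric, then $\varphi$ and $\log(\omega_\varphi^n/\mu)$ are bounded, and on $X_\reg$ the current $\omega_\varphi$ is a smooth K\"ahler metric of constant scalar curvature.
\item[{\rm(2)}] If $\omega_{\varphi_0}$ and $\omega_{\varphi_1}$ are two cscK metrics, then there exists $f\in\Aut_0(X,L)$ such that $f^\star\omega_{\varphi_0}=\omega_{\varphi_1}$.
\end{enumerate}
\end{thm}

\noindent Let $(\Sigma,0)$ be a pointed smooth algebraic curve. A \emph{polarized family} $(\cX,\cL)\to\Sigma$ will be a flat projective morphism with a relatively ample line bundle, such that $\cX$ is normal and $K_\cX$ is $\mathbb Q$-Cartier. Our main result answers the second question.

\begin{thm}\label{thm2}
Let $(\cX,\cL)$ and $(\cX',\cL')$ be two polarized families which are isomorphic over $\Sigma\setminus\{0\}$. Assume that both central fibers are klt and carry cscK metrics. Then there is an isomorphism of polarized varieties
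\[
(X_0,L_0)\simeq(X_0',L_0')
\]
which maps one metric to the other.
\end{thm}

\noindent This is the separatedness predicted by the K-moduli conjecture (cf.\ \cite{Od}), for klt varieties with a cscK metric. The automorphism groups are arbitrary, and the general fibers are not assumed to be smooth or to carry cscK metrics. In particular, they can all be isomorphic to a fixed $(X,L)$; the central fiber is then called a \emph{degeneration} of $(X,L)$.

\begin{cor}\label{cor1}
Up to isomorphism, a polarized variety has at most one klt degeneration which carries a cscK metric.
\end{cor}

\noindent Theorem \ref{thm1} also gives the singular versions of Matsushima's theorem and of Tian's properness conjecture. The energy $E$ and the distance $d_1$ are recalled in Section \ref{sect2}.

\begin{cor}\label{cor2}
A polarized klt variety $(X,L)$ carries a cscK metric if and only if there are $\delta,C>0$ such that
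\[
\cK(\varphi)\geq\delta\inf_{g\in\Aut_0(X,L)}d_1(0,g\cdot\varphi)-C
\]
for all potentials, normalized by $E=0$. In this case $\Aut(X,L)$ is reductive.
\end{cor}

For smooth central fibers, Corollary \ref{cor1} is the theorem of Chen-Sun \cite{CS}, proved with the Calabi flow and a \L ojasiewicz inequality, and the Hausdorff property of the moduli space is due to Fujiki-Schumacher \cite{FS} and Dervan-Naumann \cite{DN}. Smooth cscK degenerations are also the subject of the conjecture stated in the introduction of \cite{CPZ}. For Fano varieties, Theorem \ref{thm1} is due to Berndtsson \cite{Be} and Berman-Boucksom-Eyssidieux-Guedj-Zeriahi \cite{BBEGZ}, and Theorem \ref{thm2} to Li-Wang-Xu \cite{LWX} and Spotti-Sun-Yao \cite{SSY} in the smoothable case and to Blum-Xu \cite{BX} in general. Hattori \cite{Ha} proved separatedness under the condition of special K-stability. Uniqueness of cscK metrics with cone singularities was studied by Zheng \cite{Z}.

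When the K-energy is coercive, singular cscK metrics were constructed by Pan-T\^o-Trusiani \cite{PTT} on smoothable varieties, and by Boucksom-Jonsson-Trusiani \cite{BJT} and Pan-T\^o \cite{PT} under an assumption on a resolution. A recent preprint \cite{Ex}, of which we know only the title, concerns existence on klt varieties. We claim no priority for the existence half of Corollary \ref{cor2}, and our Section \ref{sect3} may overlap with that work.

\medskip
\noindent The proof of Theorem \ref{thm2} goes as follows. The two families induce two metrics on the same general fiber, and we join them by a geodesic. As the fiber approaches $0$, the two ends of this geodesic converge to rays on $X_0$ and on $X_0'$, along which the K-energy is bounded. By the proof of Theorem \ref{thm1}, these rays stay close to the orbits of two holomorphic vector fields. On the algebraic side, the two section rings have a common associated graded ring, as in \cite{BX}. The main difficulty in \cite{BX} is to show that this ring is finitely generated, and this is where the minimal model program enters. We avoid the question. Since the Futaki invariants of \emph{both} vector fields vanish, a count of weights shows that the common ring differs from each section ring by only $O(k^{n-1})$ dimensions in degree $k$. This is enough to identify the two varieties.

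Two questions are left open. We do not prove that every metric with the properties listed in Theorem \ref{thm1}(1) minimizes the K-energy. Nor do we treat limits which are not klt; reducible limits with cusps do occur, and Tian-Zhang \cite[Question 6.3]{TZ} ask in what sense such degenerations are unique.

\medskip
The article is organized as follows. Section \ref{sect2} contains the pluripotential theory that we need, including a convergence lemma which applies both to resolutions and to families. Theorem \ref{thm1} and Corollary \ref{cor2} are proved in Section \ref{sect3}. Theorem \ref{thm2} and Corollary \ref{cor1} are proved in Section \ref{sect4}.

\section{Preliminaries}\label{sect2}

A function on $X$ is smooth if it is locally the restriction of a smooth function on $\bP^N$, and a smooth closed $(1,1)$-form is one with smooth local potentials. Let $V=\int_X\omega^n$. For such a form $\eta$ we set $\underline\eta=nV^{-1}\int_X\eta\wedge\omega^{n-1}$ and
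\[
E(\varphi)=\frac1{n+1}\sum_{k=0}^{n}\int_X\varphi\,\omega_\varphi^k\wedge\omega^{n-k},\qquad
E_\eta(\varphi)=\sum_{k=0}^{n-1}\int_X\varphi\,\eta\wedge\omega_\varphi^k\wedge\omega^{n-1-k}.
\]
The functional $J_\eta=E_\eta-\underline\eta E$ has differential $\int\dot\varphi\,(\tr_\varphi\eta-\underline\eta)\,\omega_\varphi^n$. We write $H(\varphi)$ for the entropy of $\omega_\varphi^n$ with respect to $\mu$, so that $\cK=H+J_{-\theta}$. As functionals of the metric $he^{-\varphi}$, both $E$ and $\cK$ are independent of $h$ and $\mu$ up to additive constants. We will also use
\[
I(\varphi,v)=\int_X(\varphi-v)(\omega_v^n-\omega_\varphi^n),\qquad I_1(\varphi,v)=\int_X|\varphi-v|(\omega_v^n+\omega_\varphi^n).
\]

\noindent We recall the following facts from \cite{BBEGZ}, \cite{Da} and \cite{DG}.

\begin{enumerate}
\item[(P1)] The space $\cE^1$ has a complete distance $d_1$ comparable to $I_1$. The functionals $E$ and $E_\eta$ are continuous and bounded on bounded sets, $H$ is lower semicontinuous, and the sets $\{H\leq C,\ E=0\}$ are compact. Modulo constants, $I$ satisfies a quasi-triangle inequality and defines the same bounded sets and convergent sequences as $d_1$. If $\chi=\omega_v$ is smooth, then
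\begin{equation}\label{IJ}
\tfrac1{n+1}I(\varphi,v)\leq J_\chi(\varphi)-J_\chi(v)\leq I(\varphi,v).
\end{equation}

\item[(P2)] A path $(\varphi_s)$ is a subgeodesic if $\varphi_{\log|z|^2}(x)$ is $\omega$-psh in $(x,z)$. The geodesic joining two potentials is the largest subgeodesic lying below them at the endpoints. It is a $d_1$-geodesic which depends continuously on its endpoints, and among the subgeodesics with these endpoints it is the only one along which $E$ is affine. A geodesic $(\varphi_s)_{0\leq s\leq\ell}$ with bounded endpoints is Lipschitz in $s$, with constant $\ell^{-1}\sup|\varphi_\ell-\varphi_0|$. The uniform distance between two geodesics is maximal at an endpoint.

\item[(P3)] If $\varphi,v,w_1,\dots,w_n$ are $\omega$-psh and bounded by $\Lambda$, then
\[
\int_X|\varphi-v|\,\omega_{w_1}\wedge\dots\wedge\omega_{w_n}\leq C\,I_1(\varphi,v)^{2^{-n}}.
\]
This follows from integration by parts and the Cauchy-Schwarz inequality (cf.\ \cite[\S1]{BBEGZ}), so that $C$ depends only on $n$, $V$ and $\Lambda$.
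\end{enumerate}

\noindent By \cite{CGZ}, every $\omega$-psh function on $X$ is a decreasing limit of restrictions of smooth $\omega$-psh functions on $\bP^N$. We will need a second type of approximation. Call $\varphi$ \emph{tame} if $\omega_\varphi^n=e^F\mu$ with $F$ smooth; such potentials exist for every normalized $F$ and are bounded \cite{EGZ}. Every potential of finite entropy is a $d_1$-limit of tame ones, with convergence of the entropy. Indeed, it suffices to approximate its density in $L^1$ and in entropy, and to use (P1) together with uniqueness for the Monge-Amp\`ere equation.

\medskip
\noindent We will approximate $(X,\omega,\mu)$ in two ways.

\smallskip
\noindent\emph{(A) By a resolution.} Let $\pi:Y\to X$ be a log resolution obtained by blowing up centers over the singular locus, and let $D=\bigcup D_i$ be the exceptional divisor. We identify $Y\setminus D$ with $X_\reg$ and omit $\pi^\star$. Let $s_i$ be the section defining $D_i$. We can choose metrics with $|s_i|\leq1$ and numbers $b_i>0$ so that, if
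\[
\psi=\sum b_i\log|s_i|^2-1,
\]
then $\omega+\ddc\psi$ extends from $Y\setminus D$ to a K\"ahler form $\omega_Y$ on $Y$. The klt condition says that $\mu=e^{f}\prod|s_i|^{2a_i}\omega_Y^n$, with $f$ smooth and $a_i>-1$. For $0<\ep\leq1$ we set
\[
\omega_\ep=\omega+\ep\,\omega_Y,\qquad\mu_\ep=e^{f}\prod(|s_i|^2+\ep)^{a_i}\,\omega_Y^n.
\]
The densities of the $\mu_\ep$ are bounded in $L^p$ for some $p>1$. We will use the uniform estimate of \cite{DP}, \cite{EGZ2}: the oscillation of an $\omega_\ep$-potential is bounded, independently of $\ep$, in terms of the $L^p$ norm of its Monge-Amp\`ere density.

\smallskip
\noindent\emph{(B) By a family.} Let $X=X_0$ be the central fiber of a polarized family, and let $t$ be a local parameter at $0\in\Sigma$. The nearby fibers $X_t$ are klt. An embedding in $\bP^N\times\Sigma$ and a smooth metric on $K_{\cX/\Sigma}$ give $h_t,\omega_t,\mu_t$ and $\theta_t$, with $\pm\theta_t\leq C\omega_t$. We have
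\begin{equation}\label{mass}
\omega_t^n\leq C\mu_t,\qquad\lim_{t\to0}\mu_t(X_t)=\mu_0(X_0).
\end{equation}
The inequality holds because a power of an ambient holomorphic $n$-form is a holomorphic multiple of a local generator of $rK_{\cX/\Sigma}$. For the limit, note that $(\cX,X_0)$ is plt near $X_0$, by inversion of adjunction \cite[Theorem 5.50]{KM}. In suitable coordinates on a log resolution we have $t=\prod z_i^{m_i}$, and $\mu_t\wedge|dt/t|^2$ is a smooth positive multiple of $\bigwedge_i|z_i|^{2c_i}|dz_i/z_i|^2$. Here $c_i>0$, except for the strict transform of $X_0$, for which $c_i=0$ and $m_i=1$. On $X_t$ we eliminate one variable with $m_i>0$, choosing the equation of the strict transform if it is present. The dominated convergence theorem then gives \eqref{mass}.

\medskip
\noindent Let $(X_j,\omega_j,\mu_j)$ be a sequence of type (A) with $\ep\to0$, or of type (B) with $t\to0$; the constant sequence is of type (B). The data converge smoothly over the compact subsets of $X_\reg$, and the total masses converge. The next statement is a simple case of the compactness results of \cite{PTT}.

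\begin{lem}\label{conv}
Let $\varphi_j$ be uniformly bounded $\omega_j$-psh functions on $X_j$, with uniformly bounded entropy. Then a subsequence converges in $L^1_{\rm loc}(X_\reg)$ to a bounded $\omega$-psh function $\varphi$. The Monge-Amp\`ere measures converge weakly, and
\[
E(\varphi_j)\to E(\varphi),\qquad E_\eta(\varphi_j)\to E_\eta(\varphi),\qquad H(\varphi)\leq\liminf H(\varphi_j),
\]
where $\eta$ is any smooth closed form on $X$, respectively on $\cX$.

Moreover, a sequence of geodesics which is uniformly Lipschitz in $s$, and which satisfies these bounds locally in $s$, subconverges to a geodesic.
\end{lem}

\begin{proof}
A limit exists on $X_\reg$, and it extends to $X$ by normality. Let $v$ be one of the smooth approximants of $\varphi$ given by \cite{CGZ}; it is defined on each $X_j$. By the entropy bound, the set where the density of $\omega_{j,\varphi_j}^n$ exceeds $e^a$ has mass at most $C/a$. Hence, for every $a>0$,
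\[
\limsup_j I_1(\varphi_j,v)\leq\int_X|\varphi-v|\,\omega_v^n+e^a\int_X|\varphi-v|\,\mu+\frac Ca.
\]
Thus the left-hand side tends to $0$ as $v$ decreases to $\varphi$. By (P3), the functionals $E$ and $E_\eta$ are equicontinuous with respect to $I_1$ on uniformly bounded potentials, and their values at $v$ converge as $j\to\infty$. So their values at $\varphi_j$ converge to their values at $\varphi$.

If $g$ is smooth on $\bP^N$, the choice $\eta=\ddc g$ gives $\int g\,\omega_{j,\varphi_j}^n\to\int g\,\omega_\varphi^n$. The entropy is lower semicontinuous with respect to the weak convergence of both measures. Finally, a limit of geodesics is a subgeodesic along which $E$ is affine.
\end{proof}

\noindent Let $H_\ep$ be the entropy with respect to $\mu_\ep$. The K-energy of the K\"ahler manifold $(Y,\omega_\ep)$ is
\[
\cK_\ep=H_\ep+J_{-\theta}-J_{\rho_\ep},\qquad\rho_\ep:=\Ric(\mu_\ep)-\theta .
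\]
The form $\rho_\ep$ has no sign, but it is negligible against bounded potentials.

\begin{lem}\label{error}
Let $S$ be a product of $n-1$ currents $\omega_\ep+\ddc w_k\geq0$ with $|w_k|\leq\Lambda$. Then the total variation of the measure $\rho_\ep\wedge S$ tends to zero with $\ep$, uniformly in the $w_k$. In particular, $J_{\rho_\ep}\to0$ uniformly on potentials bounded by $\Lambda$.
\end{lem}

\begin{proof}
Let $\Theta_i$ be the curvature of $\mathcal O(D_i)$. We have $\rho_\ep=-\sum a_i\gamma_i$, where
\[
\gamma_i=\Theta_i+\ddc\log(|s_i|^2+\ep)\geq\frac{\ep}{|s_i|^2+\ep}\,\Theta_i.
\]
The Chern-Levine-Nirenberg inequality gives $\int_Y(1-\log|s_i|^2)\,\omega_Y\wedge S\leq C$. Splitting $Y$ along $|s_i|^2=\sqrt\ep$, we see that the negative part of $\gamma_i\wedge S$ has mass at most $C\sqrt\ep+C/|\log\ep|$. The integral of $\gamma_i\wedge S$ is a fixed multiple of $D_i\cdot[\omega_\ep]^{n-1}$, and this is $O(\ep)$ because $\dim\pi(D_i)\leq n-2$.
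\end{proof}

\noindent If $w$ is tame, with $\omega_w^n=e^F\mu$, we define its \emph{lift} $w^\ep\in C^\infty(Y)$ by Yau's theorem:
\[
(\omega_\ep+\ddc w^\ep)^n=c_\ep e^F\mu_\ep,\qquad E(w^\ep)=E(w).
\]
The lifts are uniformly bounded. By Lemma \ref{conv} and uniqueness they converge to $w$, and by Lemma \ref{error} we have $\cK_\ep(w^\ep)\to\cK(w)$. We recover in this way a result of \cite{PTT}.

\begin{prop}\label{convex}
The functional $\cK$ is convex along the geodesics of $\cE^1$.
\end{prop}

\begin{proof}
By approximation it suffices to prove $\cK(\varphi_s)\leq(1-s)\cK(\varphi_0)+s\cK(\varphi_1)$ for tame endpoints. The geodesics joining their lifts are uniformly bounded and Lipschitz, and $\cK_\ep$ is convex along them by \cite{BB}. By Lemma \ref{error} their entropy is bounded, and we pass to the limit with Lemma \ref{conv}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sect3}

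The main point is that \emph{every} minimizer is regular, with uniform bounds, so that we can compute along a geodesic of minimizers. As in \cite{BB}, \cite{CPZ}, \cite{BDL} and \cite{CC2}, a given minimizer will be selected by a small twist. The twisted metrics will be obtained from the system
\begin{equation}\label{system}
\omega_\varphi^n=e^F\mu_\ep,\qquad\Delta_\varphi F=\tr_\varphi\eta-\underline\eta,\qquad\sup_Y\varphi=0
\end{equation}
on $Y$, where $\omega_\varphi$ stands for $\omega_\ep+\ddc\varphi$ and $\eta$ is a closed $(1,1)$-form. Its solutions are the critical points of $H_\ep+J_{-\eta}$. The following estimates are those of Chen-Cheng \cite{CC1}, combined with a barrier along $D$ and with an argument of P\u aun \cite{Pa}.

\begin{prop}\label{est}
Let $(\varphi,F)$ be a smooth solution of \eqref{system}, with $\pm\eta\leq\Lambda\omega_\ep$ and $H_\ep(\varphi)\leq\Lambda$. Then $|\varphi|+|F|\leq C(\Lambda)$. On each compact subset of $Y\setminus D$, the metric $\omega_\varphi$ is uniformly equivalent to $\omega_Y$ and bounded in every $C^k$ norm, in terms of $\Lambda$ and of $C^\infty$ bounds for $\eta$. These bounds are independent of $\ep$. For fixed $\ep$, they hold on the whole of $Y$.
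\end{prop}

\begin{proof}
We write $\Delta=\Delta_\varphi$, and we note that $|\underline\eta|\leq n\Lambda$.

\smallskip
\noindent\emph{Step 1: bounds for $\varphi$ and $F$.} By the uniform Skoda inequality, there are $\delta\in(0,1)$ and $p>1$ such that the density of $e^{-\delta w}\mu_\ep$ is bounded in $L^p$, for every $\omega_\ep$-psh function $w$ with $\sup w=0$. Jensen's inequality and the entropy bound then give $\int|\varphi|\,\omega_\varphi^n\leq C$. So the set $\Omega=\{F-(\Lambda+1)\varphi\geq a\}$ has $\omega_\varphi^n$-mass at most $C/a$. For large $a$ we can therefore find a smooth function $g$ with
\[
0<g\leq Ca,\qquad g\geq a/C\ \text{ on }\Omega,\qquad\int g\,\omega_\varphi^n=\int\omega_\varphi^n.
\]
We solve $\omega_w^n=g\,\omega_\varphi^n$ with $\sup w=0$. On $\Omega$, the arithmetic-geometric inequality gives
\[
\Delta\big(F-(\Lambda+1)\varphi+\delta w\big)\geq-\underline\eta-n(\Lambda+1)+\delta n(a/C)^{1/n}.
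\]
We fix $a$ so that the right-hand side is positive. The maximum is then attained outside $\Omega$, hence $F\leq a-\delta w$. It follows that the densities of $\omega_\varphi^n$ and of $\omega_w^n$ are bounded in $L^p$. Thus $\varphi$ and $w$ are bounded, and $F\leq C$.

Let $w'$ be the uniformly bounded solution of $\omega_{w'}^n=c\,\mu_\ep$ with $\sup w'=0$. We have
\[
\Delta\big(F+(\Lambda+1)\varphi-w'\big)\leq C-\tr_\varphi\omega_{w'}\leq C-C^{-1}e^{-F/n},
\]
and the minimum principle gives $F\geq-C$.

\smallskip
\noindent\emph{Step 2: integral bounds for the metric.} Let $T=\tr_{\omega_Y}\omega_\varphi$ and $T'=\tr_\varphi\omega_Y$, so that $1/T\leq T'$, and let $\Delta_Y$ be the Laplacian of $\omega_Y$. We write $\mu_\ep=e^{f^+-f^-}\omega_Y^n$, where $f^\pm$ are smooth, $\ddc f^\pm\geq-C\omega_Y$ and $C\psi\leq f^\pm\leq C$. Since $\Delta_Yf^-/T\leq\Delta f^-+CT'$, the Aubin-Yau inequality gives
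\[
\Delta(\log T+f^-)\geq\frac{\Delta_YF}{T}-CT'.
\]
On $Y\setminus D$ we have $\Delta(\varphi-\psi)\leq n-T'$ and $\Delta_Y(\varphi-\psi)\leq T$. We fix $b$ so large that $G=F+b(\varphi-\psi)$ satisfies $\Delta G\leq C-T'$. Given $p\geq2$, we choose a large number $m\geq p+1$ and set
\[
u=\log T+f^--mG,\qquad G'=mG-F-f^+.
\]
Then $\omega_\varphi^n/T=e^{-u-G'}\omega_Y^n$ and $(m-1)F=G'-mb(\varphi-\psi)+f^+$. For large $m$ we obtain
\[
\Delta u\geq\frac{\Delta_YG'}{(m-1)T}+T'-C_p .
\]
We multiply by $e^{pu}\omega_\varphi^n$ and integrate by parts. There are no boundary terms, because $e^{-mG}$ vanishes to high order along $D$. The first term on the right is controlled by
\[
-\int e^{(p-1)u-G'}\Delta_YG'\,\omega_Y^n
\leq\frac{p^2}4\int e^{(p-1)u-G'}|\partial u|_Y^2\,\omega_Y^n
\leq\frac{p^2}4\int e^{pu}|\partial u|_\varphi^2\,\omega_\varphi^n,
\]
where we have integrated by parts and completed the square in $\partial G'$. After division by $m-1$, this is absorbed by the term $p\int e^{pu}|\partial u|^2_\varphi\,\omega_\varphi^n$ coming from $\Delta u$. Hence
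\[
\int e^{pu}(T'-C_p)\,\omega_\varphi^n\leq0.
\]
On the set $\{T'\leq C_p+1\}$ we have $T\leq Ce^{F+f^+-f^-}$, so $u$ is bounded above there. It follows that $\int e^{pu}\omega_\varphi^n$ is bounded. Thus $T$ and $T'$ are bounded in $L^p_{\rm loc}(Y\setminus D)$ for every $p$.

\smallskip
\noindent\emph{Step 3: local pointwise bounds.} We work on a coordinate ball in $Y\setminus D$, and we now take the traces $T,T'$ with respect to the Euclidean metric. Subtracting from $F$ a local potential of $\eta$, we get a bounded function $q$ such that $\Delta q$ is constant and $|\Ric(\omega_\varphi)+\ddc q|_\varphi\leq CT'$. In a unitary frame, the Bochner formula gives
\[
e^{-q/2}\Delta\big(e^{q/2}|\partial q|^2\big)\geq\big|q_{,ij}+\tfrac12q_{,i}q_{,j}\big|^2+|q_{,i\bar j}|^2-C(1+T')|\partial q|^2 .
\]
We also have $\Delta T\geq-T|\Ric(\omega_\varphi)|\geq-T(|q_{,i\bar j}|+CT')$. So $U=e^{q/2}|\partial q|^2+T$ satisfies
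\[
\Delta U\geq-C(1+T+T')\,U .
\]
Integrating $\Delta(q^2)$ against a cut-off function bounds $U$ in $L^1_{\rm loc}$. By Step 2 and H\"older's inequality, the Euclidean Sobolev inequality implies $\|g\|_{2\kappa}\leq C\|\,|\partial g|_\varphi\|_2$ for some $\kappa>1$ and all compactly supported $g$. The coefficient $1+T+T'$ and the gradients of the cut-off functions are bounded in every $L^p$, so Moser's iteration bounds $U$ on a smaller ball. There $\omega_\varphi$ is uniformly equivalent to $\omega_Y$ and $F$ is uniformly Lipschitz. The $C^{2,\alpha}$ estimate of \cite{W} and Schauder theory give the remaining bounds.

For fixed $\ep$, we repeat Steps 2 and 3 with $\psi=0$ and with $\omega_\ep$ in place of $\omega_Y$.
\end{proof}

\noindent Because of the form $\rho_\ep$, the functional $H_\ep+J_{-\theta}$ need not be convex. Nevertheless, its critical points become minimizers in the limit.

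\begin{lem}\label{limit}
Let $\ep_j\to0$, and let $0\leq\alpha_j\leq\Lambda\omega_{\ep_j}$ be closed forms on $Y$ which converge smoothly to a smooth closed form $\alpha$ on $X$. Let $\varphi_j$ be solutions of \eqref{system} with $\eta=\theta-\alpha_j$ and with bounded entropy. Then a subsequence converges in $C^\infty_{\rm loc}(X_\reg)$ to a minimizer $\varphi$ of $\cK+J_\alpha$, and $H_{\ep_j}(\varphi_j)\to H(\varphi)$.
\end{lem}

\begin{proof}
The convergence follows from Proposition \ref{est}, and the entropies converge because the functions $F_j$ are uniformly bounded. Let $w$ be tame, and let $\xi_j$ be the initial velocity of the geodesic from $\varphi_j$ to the lift $w^{\ep_j}$. The $\xi_j$ are uniformly bounded.

The functional $\mathcal M_j=\cK_{\ep_j}+J_{\alpha_j}$ is convex along this geodesic, and its initial slope is at least its differential at $\varphi_j$ applied to $\xi_j$. For $\cK_{\ep_j}$ this is \cite[Theorem 1.1 and Lemma 3.5]{BB}, and for $J_{\alpha_j}$ it is in \cite{C}. Since $\varphi_j$ is a critical point of $\mathcal M_j+J_{\rho_{\ep_j}}$, we get
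\[
\mathcal M_j(w^{\ep_j})-\mathcal M_j(\varphi_j)\geq-\int_Y\xi_j\big(\tr_{\varphi_j}\rho_{\ep_j}-\underline{\rho_{\ep_j}}\big)\,\omega_{\varphi_j}^n .
\]
The right-hand side tends to zero by Lemma \ref{error}. By Lemma \ref{conv}, the value of $\cK+J_\alpha$ at $\varphi$ is at most its value at $w$. The density of the tame potentials finishes the proof.
\end{proof}

\noindent We now solve the twisted equation by degree theory. A degree argument is also used in \cite{Hi}, for a different scalar curvature equation.

\begin{prop}\label{twist}
Assume that $\cK$ is bounded from below. Let $\chi=\omega_v$ be a smooth K\"ahler form, set $\chi_\ep=\chi+\ep\omega_Y$, and let $\beta>0$. Then for all small $\ep$ the system \eqref{system} with $\eta=\theta-\beta\chi_\ep$ has a solution, whose entropy is bounded independently of $\ep$.
\end{prop}

\begin{proof}
We choose $b_0>0$ with $\theta+b_0\chi\geq0$, and we move $\eta$ along the two segments
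\[
\eta=-b\chi_\ep\quad(0\leq b\leq b_0),\qquad
\eta=-(1-\tau)b_0\chi_\ep+\tau(\theta-\beta\chi_\ep)\quad(0\leq\tau\leq1).
\]
On the first segment, \eqref{system} implies that $F-b(\varphi-v)$ is constant. Jensen's inequality gives
\[
H_\ep(v)\geq\int_YF\,\chi_\ep^n=H_\ep(\varphi)+b\,I(\varphi,v)\geq H_\ep(\varphi),
\]
and $H_\ep(v)$ is bounded independently of $\ep$.

On the second segment the form $\theta-\eta$ is nonnegative, and the limit functional of Lemma \ref{limit} is
\[
(1-\tau)(H+b_0J_\chi)+\tau(\cK+\beta J_\chi).
\]
Since $H$ and $\cK$ are bounded from below, comparison with $v$ and \eqref{IJ} bound $I(\varphi,v)$ for its minimizers, uniformly in $\tau$. Hence their entropy is bounded too. Let $\Lambda$ be strictly larger than the two entropy bounds just obtained. For small $\ep$, no solution along the path has entropy equal to $\Lambda$: otherwise Lemma \ref{limit} would produce a minimizer with entropy $\Lambda$.

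Fix such an $\ep$. Given $F\in C^{3,1/2}(Y)$, let $\varphi$ be the normalized solution of $\omega_\varphi^n=ce^F\mu_\ep$, and let $\Phi_\eta(F)$ be the solution with zero $\omega_Y^n$-average of
\[
\Delta_\varphi\Phi_\eta(F)=\tr_\varphi\eta-\underline\eta .
\]
This is a continuous family of compact maps, and its fixed points give smooth solutions of \eqref{system}. Consider the bounded open set
\[
\{F:\ H_\ep(\varphi)<\Lambda,\ \|F\|_{C^{3,1/2}}<C_\ep\}.
\]
If $C_\ep$ is large, the last assertion of Proposition \ref{est} shows that there are no fixed points on its boundary. The set contains $0$, and $\Phi_0=0$. So the Leray-Schauder degree is $1$ along the whole path.
\end{proof}

\noindent The next statement contains the first part of Theorem \ref{thm1}.

\begin{thm}\label{regular}
Every minimizer $\varphi$ of $\cK$, normalized by $\sup\varphi=0$, is a smooth cscK potential on $X_\reg$. It satisfies the $\ep$-independent estimates of Proposition \ref{est}, with $F=\log(\omega_\varphi^n/\mu)$ and with constants depending only on an upper bound for $H(\varphi)$.
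\end{thm}

\begin{proof}
We choose smooth K\"ahler forms $\chi_j=\omega_{v_j}$ with $I(\varphi,v_j)\to0$, and numbers $\beta_j\in(0,1)$ such that $\beta_j\chi_j\to0$ smoothly. Proposition \ref{twist} and Lemma \ref{limit} give minimizers $\varphi_j$ of $\cK+\beta_jJ_{\chi_j}$ which are limits of solutions of \eqref{system}, with convergence of the entropy. So the $\varphi_j$ satisfy the estimates of Proposition \ref{est}, with constants depending only on an upper bound for $H(\varphi_j)$. The two minimizing properties give
\[
0\leq\cK(\varphi_j)-\cK(\varphi)\leq\beta_j\big(J_{\chi_j}(\varphi)-J_{\chi_j}(\varphi_j)\big).
\]
By \eqref{IJ} we get $I(\varphi_j,v_j)\leq(n+1)I(\varphi,v_j)$ and $\cK(\varphi_j)\to\cK(\varphi)$. Thus $\varphi_j\to\varphi$ modulo constants, and $H(\varphi_j)\to H(\varphi)$. The estimates pass to the limit. So does the equation, which becomes $\Delta_\varphi F=\tr_\varphi\theta-\underline\theta$; this says that the scalar curvature equals $\underline\theta$.
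\end{proof}

\medskip
\noindent We turn to uniqueness, in a form suited to the next section. Let $\Gamma_k=H^0(X,kL)$ and $\Gamma=\bigoplus_k\Gamma_k$. For $\sigma\in\Gamma_k$ and a bounded potential $\varphi$ we set $\|\sigma\|_\varphi^2=\sup_X|\sigma|_h^2e^{-k\varphi}$.

\begin{prop}\label{rigid}
Let $(\varphi_s)_{s\geq0}$ be a geodesic segment or ray consisting of minimizers of $\cK$. Then there is a derivation $A$ of $\Gamma$ of degree zero, diagonalizable with real eigenvalues, such that $he^{-\varphi_s}$ is the pull-back of $he^{-\varphi_0}$ by the automorphism $e^{zA}$ of $(X,L)$ whenever $s=z+\bar z$. In particular,
\begin{equation}\label{norms}
\|\sigma\|_{\varphi_s}=\|e^{-sA/2}\sigma\|_{\varphi_0}.
\end{equation}
\end{prop}

\begin{proof}
The entropy $H(\varphi_s)=\min\cK-J_{-\theta}(\varphi_s)$ is locally bounded in $s$, so Theorem \ref{regular} applies uniformly. The path is Lipschitz in the uniform norm by (P2). On $X_\reg$ the difference $\varphi_s-\varphi_{s'}$ solves a linear elliptic equation of order four, obtained by subtracting the two cscK equations. So the path is also Lipschitz in each local $C^k$ norm. Regularizing in $s$, we see that the homogeneous Monge-Amp\`ere equation takes its usual form $\ddot\varphi=|\partial\dot\varphi|^2_{\varphi}$. It follows that $\varphi_s(x)$ is smooth in $(x,s)$ for $x\in X_\reg$.

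Let $W=\nabla^{1,0}_{\varphi_s}\dot\varphi_s$. We view $\varphi$ and $F$ as functions on the product of $Y$ with an annulus, through $s=\log|\zeta|^2$, and we set $\Omega=\omega+\ddc\varphi$. Outside $D$, the local computation behind Mabuchi's convexity theorem (cf.\ \cite{BB}) gives
\begin{equation}\label{second}
(\ddc F-\theta)\wedge\Omega^n=|\dbar W|^2\,\frac{\sqrt{-1}\,d\zeta\wedge d\bar\zeta}{|\zeta|^2}\wedge\Omega^n .
\end{equation}
Let $\kappa(s)\geq0$ be a test function. Let $g_\delta=g(\delta\psi)$, where $0\leq g\leq1$, $g=0$ on $(-\infty,-2]$ and $g=1$ on $[-1,0]$. The current $\Omega$ has bounded potentials and $-\log(-\psi)$ is quasi-psh, so the measure
\[
\big(\omega_Y+\psi^{-2}\sqrt{-1}\,\partial\psi\wedge\dbar\psi\big)\wedge\Omega^n
\]
has finite mass outside $D$ over the support of $\kappa$. Hence the masses of $\ddc g_\delta\wedge\Omega^n$ and of $\sqrt{-1}\,\partial g_\delta\wedge\dbar g_\delta\wedge\Omega^n$ tend to zero with $\delta$. We multiply \eqref{second} by $\kappa g_\delta$ and integrate by parts. Since $F$ is bounded, all the terms containing derivatives of $g_\delta$ disappear in the limit. The fiber integral of $\theta\wedge\Omega^n$ is $\ddc E_\theta(\varphi_s)$, and we obtain
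\[
\int\kappa(s)\int_{X_\reg}|\dbar W|^2\,\omega_{\varphi_s}^n\,ds=\int\kappa''(s)\,(H-E_\theta)(\varphi_s)\,ds .
\]
The right-hand side vanishes, because $\cK$ is constant and $E$ is affine. So $W$ is holomorphic on $X_\reg$ for each $s$.

Let $\phi_s$ be the weight of $he^{-\varphi_s}$ in a local trivialization of $L$ over $X_\reg$. The definition of $W$ now says that $\dot\phi-W\phi$ is holomorphic. We differentiate in $s$ and use $\ddot\phi=W\dot\phi$. This gives $\dbar(\dot W\phi)=0$, hence $\dot W=0$, and therefore $\dot\phi-W\phi$ is independent of $s$ as well. The formula
\[
A\sigma=W\sigma+k(\dot\phi-W\phi)\,\sigma
\]
does not depend on the trivialization, and it defines an operator on $H^0(X_\reg,kL)$. By normality this space is $\Gamma_k$. Thus $A$ is a derivation of $\Gamma$, and $e^{zA}$ is a one-parameter subgroup of $\Aut_0(X,L)$ lifting the flow $f_z$ of $W$.

For $s=z+\bar z$, the function $|e^{zA}\sigma|^2e^{-k\phi_s}$ is annihilated by $\partial/\partial z-W$. So it is the pull-back of $|\sigma|^2e^{-k\phi_0}$ by $f_z$, which is our assertion. For imaginary $z$ we find that $e^{zA}$ preserves a norm on each $\Gamma_k$. Hence $A$ is diagonalizable with real eigenvalues.
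\end{proof}

\noindent By Proposition \ref{convex}, the geodesic joining two minimizers consists of minimizers. The proof of Theorem \ref{thm1} is therefore complete.

\begin{proof}[Proof of Corollary \ref{cor2}]
The group $\Aut(X,L)$ changes $\cK$ by additive constants, so it preserves $\cK$ as soon as $\cK$ is bounded from below. If the inequality holds, a minimizer thus exists by (P1).

Conversely, let $\varphi_0$ be a minimizer. We argue as in \cite{DR}. If the inequality fails, there are potentials $\varphi_j$, at distance $d_j\to\infty$ from the orbit of $\varphi_0$, such that $\cK(\varphi_j)-\cK(\varphi_0)=o(d_j)$. Using the group, we can assume that $d_1(\varphi_0,\varphi_j)\leq d_j+1/2$. Consider the point at distance $1$ from $\varphi_0$ on the geodesic towards $\varphi_j$. By convexity and (P1), these points subconverge to a minimizer. Its distance from the orbit is at least $1/2$, which contradicts Theorem \ref{thm1}.

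Finally, let $K\subset\Aut(X,L)$ be the stabilizer of $he^{-\varphi_0}$; it is compact. By Proposition \ref{rigid}, every automorphism is the product of an element of $K$ and of an element of $\exp(\sqrt{-1}\,{\rm Lie}\,K)$. So $K$ is Zariski dense, and $\Aut(X,L)$ is reductive.
\end{proof}

\section{Uniqueness of cscK degenerations}\label{sect4}

We first describe the rays on a cscK variety along which the K-energy stays bounded. Let $N_k=\dim\Gamma_k$. If $A$ is a derivation as in Proposition \ref{rigid}, we denote by $\cG^\lambda_k\subset\Gamma_k$ the sum of its eigenspaces with eigenvalue at least $\lambda$.

\begin{lem}\label{ray}
Assume that $(X,L)$ carries a cscK metric. Let $(u_s)_{s\geq0}$ be a geodesic ray with $|u_s|\leq Cs$ and $\sup_s\cK(u_s)<\infty$, and write $E(u_s)=eVs$. Then there is a derivation $A$ of $\Gamma$ of degree zero, diagonalizable with real eigenvalues, with the following properties.
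\begin{enumerate}
\item[{\rm(1)}] If $\sigma\in\Gamma_k$ and $\log\|\sigma\|^2_{u_s}\leq C-\lambda s$ for all $s$, then $\sigma\in\cG_k^\lambda$.
\item[{\rm(2)}] We have $\tr(A|_{\Gamma_k})=e\,kN_k+O(k^{n-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi_0$ be a minimizer; it is bounded. For $\ell\geq1$, consider the geodesic from $\varphi_0$ to $u_\ell$, parametrized by $[0,\ell]$. By (P2) these geodesics are uniformly Lipschitz, and they stay within $\sup|\varphi_0|$ of $u_s$. At time $s$ their K-energy is at most $\min\cK+Cs/\ell$. By Lemma \ref{conv} they subconverge, as $\ell\to\infty$, to a ray $(\varphi_s)$ of minimizers with $|\varphi_s-u_s|\leq\sup|\varphi_0|$. Let $A$ be given by Proposition \ref{rigid}. Then (1) follows from \eqref{norms}.

The closure of $\{e^{\sqrt{-1}\,\tau A}\}_{\tau\in\mathbb R}$ is a compact torus. So $A$ is a real linear combination of commuting generators $A_i$ of $\bC^\star$-actions on $(X,L)$. For each of them we have an expansion
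\[
\frac{\tr(A_i|_{\Gamma_k})}{kN_k}=e_i+\frac{f_i}{k}+O(k^{-2}),
\]
where $-2f_i$ is the Donaldson-Futaki invariant of the corresponding product test configuration. By the slope formulas of \cite[\S3 and \S4]{BHJ}, which hold on klt varieties, the slope of $E/V$ along the orbit of a smooth torus-invariant metric is $e_i$, and the slope of $\cK$ is a positive multiple of $-f_i$. Since $\cK$ is bounded from below, and the same applies to $-A_i$, we have $f_i=0$. The slope of $E$ is linear in the generator, and it is unchanged if we start the orbit at another bounded metric. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We equip both families with the data of (B), those of the second family being marked with a prime. For $t\neq0$ we identify $(X_t,L_t)$ with $(X_t',L_t')$.

\smallskip
\noindent\emph{Step 1: two rays.} Let $\ell=-\log|t|^2$ and write $h_t'=h_te^{-\varphi_t}$. The two metrics come from bases of sections which differ by a matrix meromorphic in $t$, so $|\varphi_t|\leq C\ell$. Let $(u_{t,s})_{0\leq s\leq\ell}$ be the geodesic from $0$ to $\varphi_t$ on $X_t$. It is Lipschitz in $s$, uniformly in $t$.

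Let $\cK_t$ be the K-energy of $X_t$ defined by $\omega_t$ and $\mu_t$. Along some sequence $t\to0$ the limits
\[
e=\lim\frac{E(\varphi_t)}{V\ell}\in\mathbb R,\qquad\delta=\lim\frac{\cK_t(\varphi_t)-\cK_t(0)}{\ell}\in[-\infty,\infty]
\]
exist. Both change sign if we exchange the two families, so we may assume that $\delta\leq0$. By \eqref{mass} we have $\cK_t(0)\leq C$. Proposition \ref{convex}, applied on $X_t$, gives
\[
\limsup_{t\to0}\cK_t(u_{t,s})\leq C+\delta s\qquad(s>0).
\]
Since $|u_{t,s}|\leq Cs$, the entropy is bounded locally in $s$. By Lemma \ref{conv}, a subsequence converges to a geodesic ray $(u_s)$ on $X_0$ with
\[
|u_s|\leq Cs,\qquad E(u_s)=eVs,\qquad\cK(u_s)\leq C+\delta s.
\]
The K-energy of $X_0$ is bounded from below, so $\delta=0$. The same argument therefore applies to the reversed geodesics. It gives a ray $(u_s')$ on $X_0'$ with bounded K-energy and with $E(u'_s)=-eVs$.

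Let $A$ and $A'$ be the derivations given by Lemma \ref{ray} on the section rings $\Gamma$ and $\Gamma'$ of the two central fibers. These fibers have the same Hilbert polynomial, hence
\begin{equation}\label{traces}
\tr(A|_{\Gamma_k})+\tr(A'|_{\Gamma_k'})=O(k^{n-1}).
\end{equation}

\noindent\emph{Step 2: a common algebra.} From now on we only consider degrees $k\geq k_0$, where $k_0$ is so large that the direct images of $k\cL$ and $k\cL'$ commute with base change near $0$. Their stalks $\cV_k$ and $\cV_k'$ at $0$ are two lattices in the same vector space over the function field of $\Sigma$, and
\[
\cV_k/t\cV_k=\Gamma_k,\qquad\cV'_k/t\cV'_k=\Gamma'_k.
\]
There are a basis $(\sigma_i)$ of $\cV_k$ and integers $\lambda_1\geq\dots\geq\lambda_{N_k}$ such that $(t^{-\lambda_i}\sigma_i)$ is a basis of $\cV_k'$. Following \cite{BX}, we consider the bigraded algebra $B=\bigoplus_{k,\lambda}B_{k,\lambda}$, where
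\[
B_{k,\lambda}=\frac{\cV_k\cap t^\lambda\cV_k'}{(t\cV_k\cap t^\lambda\cV_k')+(\cV_k\cap t^{\lambda+1}\cV_k')},\qquad\lambda\in\bZ.
\]
The $\sigma_i$ with $\lambda_i=\lambda$ form a basis of $B_{k,\lambda}$, so $B_k=\bigoplus_\lambda B_{k,\lambda}$ has dimension $N_k$.

Let $\sigma\in\cV_k\cap t^\lambda\cV_k'$. For a suitable constant $C_\sigma$ and all small $t$, the subgeodesic
\[
s\longmapsto k^{-1}\big(\log|\sigma|^2_{h_t}+\lambda s-C_\sigma\big)
\]
lies below $0$ at $s=0$ and below $\varphi_t$ at $s=\ell$. So it lies below $u_{t,s}$. In the limit we get $\log\|\sigma|_{X_0}\|^2_{u_s}\leq C_\sigma-\lambda s$. By Lemma \ref{ray} and by symmetry,
\begin{equation}\label{incl}
\sigma|_{X_0}\in\cG_k^\lambda,\qquad(t^{-\lambda}\sigma)|_{X_0'}\in(\cG')_k^{-\lambda}.
\end{equation}
Let $p(\sigma)$ be the component of $\sigma|_{X_0}$ in the $\lambda$-eigenspace of $A$, and let $p'(\sigma)$ be the component of $(t^{-\lambda}\sigma)|_{X_0'}$ in the $(-\lambda)$-eigenspace of $A'$. By \eqref{incl}, both vanish on the denominator of $B_{k,\lambda}$. Since $A$ and $A'$ are derivations, we obtain homomorphisms of graded algebras
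\[
\Gamma\overset{p}{\longleftarrow}B\overset{p'}{\longrightarrow}\Gamma'.
\]

\noindent\emph{Step 3: counting weights.} We claim that in degree $k$ the kernels and the cokernels of $p$ and $p'$ have dimension $O(k^{n-1})$.

Let $\cF_k^\lambda\subset\Gamma_k$ be the span of the $\sigma_i|_{X_0}$ with $\lambda_i\geq\lambda$, and let $\nu_1\geq\dots\geq\nu_{N_k}$ be the eigenvalues of $A$ on $\Gamma_k$. By \eqref{incl} we have $\cF_k^\lambda\subset\cG_k^\lambda$, hence $\nu_i\geq\lambda_i$ for all $i$. In the same way $\tr(A'|_{\Gamma_k'})\geq-\sum\lambda_i$. Together with \eqref{traces}, this gives
\begin{equation}\label{defect}
\sum_i|\nu_i-\lambda_i|=\tr(A|_{\Gamma_k})-\sum_i\lambda_i=O(k^{n-1}).
\end{equation}

We deduce first that the eigenvalues of $A$ are integers. Suppose that some eigenvector of degree $m$ has an eigenvalue at distance $3d>0$ from $\bZ$. By \eqref{defect}, all but $O(k^{n-1})$ of the eigenvalues in degree $k$ are within $d$ of $\bZ$. Multiplication by our eigenvector is injective, so in degree $k+m$ there are $N_k-O(k^{n-1})$ eigenvalues at distance at least $2d$ from $\bZ$. This contradicts \eqref{defect} for large $k$.

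The sum in \eqref{defect} is therefore equal to $\sum_{\lambda\in\bZ}\dim\cG_k^\lambda/\cF_k^\lambda$. The cokernel of $p$ in degree $k$ is
\[
\bigoplus_{\lambda\in\bZ}\cG_k^\lambda\big/\big(\cF_k^\lambda+\cG_k^{\lambda+1}\big),
\]
so its dimension is $O(k^{n-1})$. The kernel has the same dimension, because $\dim B_k=N_k$. The argument for $p'$ is identical, and the claim is proved.

\smallskip
\noindent\emph{Step 4: the isomorphism.} The maps $p$ and $p'$ have the same kernel. Indeed, suppose that $b\in B_m$ satisfies $p(b)=0$ and $p'(b)\neq0$. Then $bB_k\subset\Ker p$, whereas $p'(bB_k)=p'(b)p'(B_k)$ has dimension $N_k-O(k^{n-1})$. This is impossible for large $k$. So $Q=B/\Ker p$ is a graded subalgebra of both $\Gamma$ and $\Gamma'$, of codimension $O(k^{n-1})$ in degree $k$.

If $\sigma\in\Gamma_m$ is nonzero, then $\sigma Q_k\cap Q_{k+m}\neq0$ for large $k$, by a count of dimensions. The same holds for $\Gamma'$. Thus $Q$, $\Gamma$ and $\Gamma'$ have the same homogeneous fractions. This gives a birational map between $X_0$ and $X_0'$, together with an identification of the rational sections of $L_0$ and of $L_0'$. We pull both bundles back to a common resolution $Z$. There is a divisor $P$ on $Z$ such that
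\[
\dv_{L_0}(\sigma)=\dv_{L_0'}(\sigma)+kP
\]
for every nonzero rational section $\sigma$ of degree $k$. Let $P_+$ be the positive part of $P$. If $\sigma\in Q_k$, both divisors of $\sigma$ are effective, so $\dv_{L_0}(\sigma)\geq kP_+$. Since $\dim Q_k=N_k-O(k^{n-1})$, we get
\[
\vol(L_0-P_+)=\vol(L_0).
\]
By \cite[Theorem A]{FKL}, an effective divisor which can be subtracted from a big divisor without changing the volume is contained in the negative part of its divisorial Zariski decomposition. As $L_0$ is nef on $Z$, this gives $P_+=0$. By symmetry $P=0$.

So $L_0$ and $L_0'$ have isomorphic pull-backs to $Z$. Both varieties are normal, hence their section rings are isomorphic, and $(X_0,L_0)\simeq(X_0',L_0')$. By Theorem \ref{thm1}, we can compose this isomorphism with an automorphism so that it matches the two cscK metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Consider a family whose fibers over the punctured curve are all isomorphic to $(X,L)$. The scheme of isomorphisms between $(X,L)$ and these fibers is of finite type and dominates the base. So, after a finite base change and after shrinking the base, the family is trivial away from the central point. Base change does not affect the central fiber, and it preserves the conditions in the definition of a polarized family, since the fibers are normal. Two degenerations can thus be realized by families over the same pointed curve which are isomorphic away from $0$, and Theorem \ref{thm2} applies.
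\end{proof}

\end{document}
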